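\documentclass[10pt,reqno]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\h}{\mathbf h}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
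\newcommand{\hL}{\widehat L}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{Tracy--Widom limit for sparse stochastic block models\\ down to the critical degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the extremal eigenvalues of stochastic block models with $N$ vertices, a fixed number of communities of arbitrary proportions, and mean degree of order $d$. We identify a constant $b_*$ such that, for $d\ge(b_*+\epsilon)\log N$, the largest eigenvalues of the centered adjacency matrix converge to the Airy$_1$ point process after a random shift and rescaling. The shift is asymptotically Gaussian and independent of the limit. The constant $b_*$ is sharp. For $d\ll N^{2/3}$ the same limit holds for the adjacency matrix itself, once its outliers are removed. Earlier results required $d\ge N^{1/3+\epsilon}$ for balanced block models and $d\ge N^\epsilon$ for Erd\H os--R\'enyi graphs.
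\end{abstract}

\section{Introduction}

Many networks split into communities, and the eigenvalues of the adjacency matrix are a standard tool for finding them. The benchmark for such methods is the stochastic block model (SBM), in which the vertices are divided into $K$ classes and the probability of an edge depends only on the classes of its endpoints; see the survey \cite{Abbe}. Tests for the number of communities compare the largest eigenvalue of the centered adjacency matrix with the Tracy--Widom law (\cite{BS,Lei}). Since real networks are sparse, one would like to know how small the mean degree $d$ can be before this law disappears from the spectrum.

Hwang, Lee and Yang \cite{HwLY} proved the Tracy--Widom limit for the centered SBM with communities of equal size, two edge probabilities of the same order, and $d\ge N^{1/3+\epsilon}$. Their work extends \cite{EKYY,LS} on the Erd\H os--R\'enyi graph, which is the case $K=1$. In that case more is known. Huang, Landon and Yau \cite{HLY} found that a Gaussian fluctuation takes over at $d\asymp N^{1/3}$, and He and Knowles \cite{HK} showed that it persists for $d\ge N^\epsilon$. In the same range, Lee \cite{Lee} proved rigidity around a random edge, and Huang and Yau \cite{HY} proved the Tracy--Widom limit around that edge; see \cite{HHW} for the non-centered matrix. These proofs use expansions in $d^{-1/2}$ of bounded order, so they need $d$ to be a power of $N$.

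At the other end, vertices of large degree create eigenvalues outside the bulk when $d<(b_*-\epsilon)\log N$, where $b_*=1/(\log4-1)$ (\cite{ADK1,TY}). To our knowledge, the edge fluctuations were unknown throughout the range $b_*\log N<d\le N^{o(1)}$, even for $K=1$. Henheik and Knowles recently proved bulk universality for $d\ge(\log N)^{2+\epsilon}$, and they state edge universality up to a random shift as an expected result \cite[Remark 1.6]{HeK}.

In this paper we treat the whole range, for general block models. We prove
\begin{enumerate}[(1)]
\item the Tracy--Widom limit around a random edge, and the Gaussian limit of that edge, whenever no vertex has too large a weighted degree (Theorem \ref{thm:main} and Corollary \ref{cor:phase}),
\item the sharpness of the degree condition (Theorem \ref{thm:sharp}), and
\item an explicit formula for the threshold $b_*$ of the SBM, and the same limit for its non-centered adjacency matrix (Theorem \ref{thm:sbm}).
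\end{enumerate}
We keep $K$ fixed, we give no rate of convergence, and we leave open the boundary case $d/\log N\to b_*$.

The limit is identified by a recent theorem of Bourgade and Huang \cite{BH}, according to which the loop equations characterize the Airy process. Edge loop equations were used for regular graphs in \cite{HMY}. Our task is to derive these equations when $d^{-1/2}$ is only logarithmically small. The idea of a random edge is taken from \cite{HLY,Lee,HY}. We construct it from a cavity recursion (cf.\ \cite{BL}) in which the squared entries are \emph{centered}, which makes the recursion a contraction. We do not prove a strong local law. We work near a point to the right of the spectrum at which the resolvent has the correct size by definition, as in the barrier method of \cite{BSS}, and the loop equation then locates this point.

Section \ref{sec:def} contains the model and the results. Section \ref{sec:strategy} outlines the proof and states the results that we quote. Section \ref{sec:weak} proves a weak local law, Section \ref{sec:edge} constructs the random edge, and Section \ref{sec:sce} derives the self-consistent equation. The proofs are completed in Section \ref{sec:TW}. Appendix \ref{app} contains the estimates on the cavity recursion.

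\begin{remark}[Notational remark]
The letters $c,C$ denote positive constants independent of $N$, and $N$ is always large. An event has \emph{high probability} if its complement has probability $O(N^{-D})$ for every $D$. The symbols $O_\P,o_\P$ refer to tightness and to convergence in probability. We write $\av{x_i}=N^{-1}\sum_ix_i$, with a subscript if the index is ambiguous. Euclidean and operator norms in dimension $N$ are denoted by $\|\cdot\|$. Throughout,
\[
\theta:=N^{-1/3},\qquad\eta:=N^{-2/3}.
\]
\end{remark}

\section{Definition and main results}\label{sec:def}

\subsection{Models and notations}

Fix $K\ge1$. Let $\{1,\dots,N\}=V_1\cup\dots\cup V_K$ be a partition and $\pi_a:=|V_a|/N$. The indices $a,b$ label communities. For any family $(x_a)$ we write $x_i:=x_a$ when $i\in V_a$. Products and quotients of vectors are taken entrywise.

\begin{assumption}[Sparse block matrix]\label{ass}
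The matrix $H$ is real symmetric with zero diagonal. The entries $(H_{ij})_{i<j}$ are independent and centered, and the law of $H_{ij}$ depends only on the communities of $i$ and $j$. Put $S_{ab}:=N\E H_{ij}^2$ for $i\in V_a$, $j\in V_b$, $i\neq j$. We assume that
\begin{enumerate}[(1)]
\item each $\pi_a$ has a positive limit, and $S=(S_{ab})$ converges to a nonzero irreducible matrix;
\item $|H_{ij}|\le1/q$, where $q^2\ge c\log N$.
\end{enumerate}
\end{assumption}

Note that $q\le C\sqrt N$. We denote the eigenvalues of $H$ by $\lambda_1\ge\dots\ge\lambda_N$, and we set
\[
W_{ij}:=H_{ij}^2-\E H_{ij}^2 .
\]
To leading order, the spectral edge is given by a variational formula of Lehner's type \cite{Leh}:
\[
L_0:=\min_{x\in(0,\infty)^K}\max_a\Theta_a(x),\qquad \Theta_a(x):=\frac1{x_a}+\sum_bS_{ab}\pi_bx_b .
\]
The function $\max_a\Theta_a$ is convex with compact sublevel sets. At a minimizer $\fm$ there is a probability vector $p$, supported on the maximizing indices, with $\sum_ap_a\nabla\Theta_a(\fm)=0$. This reads
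\begin{equation}\label{eq:pr}
p_a=\pi_a\fm_a^2r_a,\qquad r:=Sp .
\end{equation}
By irreducibility $p>0$, so $\Theta_a(\fm)=L_0$ for all $a$. From \eqref{eq:pr} we get
\begin{equation}\label{eq:convex}
\sum_ap_a\Theta_a(x)=L_0+\sum_ap_a\frac{(x_a-\fm_a)^2}{\fm_a^2x_a}.
\end{equation}
Hence $\fm$ is unique, and so is $p$ by the Perron--Frobenius theorem. All these quantities have positive limits as $N\to\infty$. We define
\[
\gamma:=\Big(\sum_a\pi_a\fm_a^3r_a^3\Big)^{1/3},\qquad
\cX:=\frac1N\sum_{i,j}r_i\fm_i^2\fm_jW_{ij},\qquad\sigma^2:=\operatorname{Var}\cX\le\frac C{Nq^2},
\]
with $\cX/\sigma:=0$ if $\sigma=0$. If $\sum_bS_{ab}\pi_b=1$ for all $a$, then $L_0=2$ and $\fm_a=r_a=\gamma=1$.

\begin{assumption}[Degree condition]\label{ass:D}
The weighted degrees $D_i:=\sum_jH_{ij}^2\fm_j$ satisfy $\sum_i\P(D_i>L_0-3c_0)\to0$ for some constant $c_0>0$.
\end{assumption}

Since $\E D_i\le L_0-1/\fm_i$, Bernstein's inequality shows that this condition is automatic if $q^2\gg\log N$.

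\subsection{Main results}

Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process, so that $\mathfrak a_1$ has the GOE Tracy--Widom law.

\begin{theorem}[Tracy--Widom limit]\label{thm:main}
Suppose that Assumptions \ref{ass} and \ref{ass:D} hold. Let $\hL$ be the function of $W$ defined in \eqref{eq:hL}, and let $L:=\E\hL$.
\begin{enumerate}[(1)]
\item For every fixed $k$,
\[
\gamma^{-1}N^{2/3}\big(\lambda_1-\hL,\dots,\lambda_k-\hL\big)\Longrightarrow(\mathfrak a_1,\dots,\mathfrak a_k),
\]
and this vector is asymptotically independent of $\cX/\sigma$.
\item We have $\|\hL-L-\cX\|_{L^2}\le q^{-3/2}N^{-1/2}$ and
\begin{equation}\label{eq:L}
L=L_0+\frac1N\sum_{i,j}r_i\fm_i^3\fm_j^2\,\E W_{ij}^2+O\big(q^{-4}+N^{-1+o(1)}\big).
\end{equation}
\end{enumerate}
\end{theorem}

The smallest eigenvalues are covered by passing to $-H$. The summands of $\cX$ are $O(N^{-1}q^{-2})$, so Lindeberg's theorem gives the following consequence.

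\begin{corollary}\label{cor:phase}
Suppose in addition that $\sigma\ge c/(q\sqrt N)$ and $\sigma/(\sigma+\gamma N^{-2/3})\to\alpha\in[0,1]$. Then
\[
\frac{\lambda_1-L}{\sigma+\gamma N^{-2/3}}\Longrightarrow\alpha\mathcal Z+(1-\alpha)\mathfrak a_1,
\]
where $\mathcal Z$ is a standard Gaussian variable independent of $\mathfrak a_1$.
\end{corollary}

The level $L_0$ in Assumption \ref{ass:D} cannot be raised.

\begin{theorem}\label{thm:sharp}
Suppose that Assumption \ref{ass} holds and that $\P(\max_iD_i\ge L_0+c)\to1$ for some $c>0$. Then $\P(\lambda_1>L_0+\epsilon)\to1$ for some $\epsilon>0$.
\end{theorem}

\begin{remark}
In \cite{HwLY} the entries satisfy $\E|H_{ij}|^k\le C_k/(Nq_0^{k-2})$ with $q_0\ge N^\phi$. Truncating them at $N^\epsilon/q_0$ and recentering changes the matrix by $O(N^{-D})$ with high probability. Thus Theorem \ref{thm:main} applies, with $q=q_0N^{-\epsilon}/2$, for every $\phi>0$. If $\phi>1/6$, then $\hL-L$ and the error in \eqref{eq:L} are $o_\P(N^{-2/3})$, and we recover the Tracy--Widom theorem of \cite{HwLY} for fixed $K$.
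\end{remark}

\subsection{Applications to the adjacency matrix of the sparse SBM}

Fix a nonzero, symmetric, irreducible matrix $(c_{ab})$ with nonnegative entries, and let $k_+$ be the number of its positive eigenvalues. Assume that each $\pi_a$ has a positive limit. Let $A$ be the adjacency matrix of the SBM with edge probabilities $c_{ab}d/N$, where $c\log N\le d=o(N)$. Then $H:=(A-\E A)/\sqrt d$ satisfies Assumption \ref{ass} with $q=\sqrt d$. Using the limiting values of $\pi$, $\fm$ and $L_0$, set
\[
I_a(x):=\sup_{t\in\R}\Big(tx-\sum_b\pi_bc_{ab}(e^{t\fm_b}-1)\Big),\qquad b_*:=\frac1{\min_aI_a(L_0)} .
\]
If $\sum_bc_{ab}\pi_b=1$ for all $a$, as for normalized balanced models, then $b_*=1/(\log4-1)$.

\begin{theorem}\label{thm:sbm}
\begin{enumerate}[(1)]
\item If $\liminf d/\log N>b_*$, then Theorem \ref{thm:main} and Corollary \ref{cor:phase} apply to $H$, with
\[
\sigma^2=\frac{1+o(1)}{2Nd}\sum_{a,b}\pi_a\pi_bc_{ab}\,\fm_a^2\fm_b^2(r_a\fm_a+r_b\fm_b)^2 .
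\]
In particular, $\lambda_1$ has Gaussian fluctuations for $d\ll N^{1/3}$ and Tracy--Widom fluctuations for $d\gg N^{1/3}$.
\item If moreover $d\ll N^{2/3}$, then $\lambda_{k_++j}(A/\sqrt d)=\lambda_j+o_\P(N^{-2/3})$ for every fixed $j\ge1$.
\item If $d/\log N$ has a limit in $(0,b_*)$, then $\P(\lambda_1>L_0+\epsilon)\to1$ for some $\epsilon>0$.
\end{enumerate}
\end{theorem}

The restriction $d\ll N^{2/3}$ comes only from the zero diagonal. The proof gives (2) for all $d$ as in (1) if $A$ is replaced by $A+\diag(c_{ii}d/N)$.

\section{Strategy and outline of the proof}\label{sec:strategy}

\subsection{Main strategy for the proof}

We use the resolvent $R(z):=(z-H)^{-1}$, which is positive definite for real $z>\lambda_1$. Put
\[
m_a(z):=\frac1N\sum_{i\in V_a}R_{ii}(z),\qquad Y(z):=z\one-Sm(z)\in\C^K .
\]
Let $\tau>\lambda_1$ be the solution of
\[
\tr R(\tau)^2=N^{4/3}.
\]
Then $\eta\le\tau-\lambda_1\le N^{-1/6}$. The off-diagonal entries of $R(\tau)$ are $O(\theta)$ in mean square, wherever $\tau$ may be.

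We compare $R_{ii}(z)$, for $z$ near $\tau$, with the solution $g_i(y)$ of a cavity recursion whose parameter $y$ is near $Y(\tau)$. This gives an equation for $m(z)$ with error $o(\theta^2)$, valid when tested against random variables that depend weakly on each row of $H$. Its imaginary part locates $Y(\tau)$, and its real part then locates $\tau$. Its terms of order $\theta^2$ form the loop equations.

A holomorphic map $s:\C_+\to\C_+\cup\R$ is a \emph{particle-generated Nevanlinna function} if the measure in its Nevanlinna representation is a locally finite sum of unit point masses. We extend it by $s(\bar w)=\overline{s(w)}$ and write
\[
\mathcal K(w,w'):=\partial_{w'}\frac{s(w)-s(w')}{w-w'} .
\]

\begin{theorem}[{Bourgade--Huang \cite[Theorem 1.11]{BH}, case $\beta=1$}]\label{thm:BH}
Let $s$ be a random particle-generated Nevanlinna function whose values have finite moments of all orders. Suppose that, for all $k\ge0$ and $w,w_1,\dots,w_k\in\C\setminus\R$,
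\[
\E\Big[\big(s(w)^2+s'(w)-w\big)\prod_js(w_j)+2\sum_j\mathcal K(w,w_j)\prod_{l\ne j}s(w_l)\Big]=0 .
\]
Then the poles of $s$ form the Airy$_1$ point process.
\end{theorem}

\subsection{Minors and large deviation estimates}

Given $i$, let $\h$ be the $i$-th column of $H$ and let $H^{(i)}$ be the minor without row and column $i$. A superscript $(i)$ marks a quantity computed from $H^{(i)}$, with the same normalization and with entries of index $i$ set to zero. A function of $H^{(i)}$ is called \emph{$i$-free}. We write $\E_i,\P_i$ for integration over $\h$, and $Q_i:=1-\E_i$. The Schur complement formula gives
\begin{equation}\label{eq:schur}
\frac1{R_{ii}}=z-\sum_jH_{ij}^2R^{(i)}_{jj}-Z_i,\qquad Re_i=R_{ii}(e_i+R^{(i)}\h),\qquad R^{(i)}=R-\frac{Re_ie_i^TR}{R_{ii}},
\end{equation}
where $Z_i:=\sum_{j\ne k}H_{ij}H_{ik}R_{jk}^{(i)}$. Burkholder's inequality for the vertex exposure martingale gives
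\begin{equation}\label{eq:ES}
\|X-\E X\|_{L^n}\le C_n\Big(\sum_i\|Q_iX\|_{L^n}^2\Big)^{1/2},\qquad n\ge2 .
\end{equation}
Note that $\|Q_iX\|_{L^n}\le2\|X-X'\|_{L^n}$ for every $i$-free $X'$.

The next lemma is a special case of the Rosenthal and Bennett inequalities for martingales in Hilbert spaces \cite[Theorems 4.1 and 3.4]{Pin}.

\begin{lemma}
Let $v_j$ be vectors that depend only on $H^{(i)}$ and $(H_{il})_{l<j}$, and let $\Sigma:=\sum_jH_{ij}v_j$. For $n\ge2$,
\begin{equation}\label{eq:ros}
\E_i\|\Sigma\|^n\le C_n\E_i\big[\av{\|v_j\|^2}^{n/2}+q^{2-n}\av{\|v_j\|^n}\big].
\end{equation}
If $\max_j\|v_j\|\le\alpha_\infty$ and $\av{\|v_j\|^2}\le\alpha_2^2$ with $i$-free $\alpha_\infty,\alpha_2$, then
\begin{equation}\label{eq:ben}
\P_i(\|\Sigma\|\ge t)\le2\Big(\frac{Cq\alpha_2^2}{t\alpha_\infty}\Big)^{tq/\alpha_\infty}.
\end{equation}
Both bounds also hold with $qW_{ij}$ in place of $H_{ij}$.
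\end{lemma}

Set $\omega:=\log q$. Applying \eqref{eq:ben} with $\alpha_\infty+qN^\epsilon\alpha_2$ in place of $\alpha_\infty$, we find for every fixed $\epsilon>0$ that
\begin{equation}\label{eq:LD}
\|\Sigma\|\le\omega\big(\alpha_\infty/q+N^\epsilon\alpha_2\big)\quad\text{with high probability.}
\end{equation}
Finally, a symmetric matrix $X$ with independent centered entries satisfies
\[
\P\Big(\|X\|\ge C\max_i\Big(\sum_j\E X_{ij}^2\Big)^{1/2}+t\Big)\le N\exp\Big(-\frac{ct^2}{\max_{i,j}\|X_{ij}\|_{L^\infty}^2}\Big)
\]
by \cite[Corollary 3.12 and Remark 3.13]{BvH}. Hence $\P(\|H\|>C_0)\le N^{-2}$ for a constant $C_0$. Together with \eqref{eq:ben}, this bound also shows that
\[
\cG:=\Big\{\|W\|\le\omega/q,\ \max_i\sum_j|W_{ij}|\le\omega\Big\}
\]
has high probability.

\section{Proof of weak local law}\label{sec:weak}

\subsection{Self-consistent equation on the real axis}

When $q^2\asymp\log N$, only most of the entries $R_{ii}$ are close to their block averages. As in \cite{ADK2}, we treat the typical vertices first and then the remaining ones.

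\begin{lemma}\label{lem:step}
Suppose that Assumption \ref{ass} holds and fix $\Lambda_0>0$. With high probability the following holds, uniformly over all $E\in[\tau,2N]$ with $\max_jR_{jj}(E)\le\Lambda_0$. The vector $x:=1/Y(E)$ has entries in $(0,2\Lambda_0]$, and for all $a$ and $i$,
\begin{equation}\label{eq:step}
\Theta_a(x)=E+o(1),\qquad\frac1{R_{ii}(E)}=E-\sum_jH_{ij}^2x_j+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Rounding $E$ up to a grid of mesh $N^{-10}$, we may take it deterministic. On the event in question $0\le R^{(i)}\le R\le N^{2/3}$. So $R^{(i)}$ has bounded entries and columns of norm $O(N^{1/3})$, and these properties are $i$-free.

Put $\xi_k:=\sum_{j<k}H_{ij}R^{(i)}_{jk}$. By \eqref{eq:LD}, for scalars and for vectors,
\[
|\xi_k|+|(R^{(i)}\h)_k|\le C\omega/q+N^{-1/7},\qquad\av{\xi_k^2}^{1/2}\le N^{-1/7}.
\]
We apply \eqref{eq:LD} again to the martingale $Z_i=2\sum_kH_{ik}\xi_k$, stopped when these bounds on $\xi$ fail, and obtain $Z_i=o(1)$. Also $R_{jj}-R_{jj}^{(i)}=R_{ii}(R^{(i)}\h)_j^2=o(1/\omega)$ for $j\ne i$. Thus, on $\cG$,
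\begin{equation}\label{eq:step2}
\frac1{R_{ii}}=Y_i-\sum_jW_{ij}R_{jj}+o(1).
\end{equation}
Since $\|W\|=o(1)$, we get $\av{|1/R_{ii}-Y_i|^2}=o(1)$. Therefore $Y_a\ge1/(2\Lambda_0)$ and $\av{|R_{ii}-x_i|^2}=o(1)$, which gives the first equation.

By \eqref{eq:schur}, $x-x^{(i)}=O(\theta)$. So the $i$-free numbers $v_j:=R^{(i)}_{jj}-x_j^{(i)}$ are bounded, and $\av{v_j^2}\le\alpha_2^2$ for a deterministic $\alpha_2=o(1)$. Apply \eqref{eq:ben} to $qW_{ij}$ with $t=q|\log\alpha_2|^{-1/2}$. As $q^2\ge c\log N$, it shows that $\sum_jW_{ij}v_j=o(1)$ with high probability. We can thus replace $R_{jj}$ by $x_j$ in \eqref{eq:step2}, which gives the second equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
On the event $\lambda_1\le L_0+\epsilon$, Lemma \ref{lem:step} applies at $E=L_0+2\epsilon$ with $\Lambda_0=1/\epsilon$. The first equation in \eqref{eq:step} bounds $x$ independently of $\epsilon$, and then \eqref{eq:convex} gives $|x-\fm|\le C\sqrt\epsilon$. Since $R_{ii}>0$, the second equation gives $(1-C\sqrt\epsilon)\max_iD_i\le L_0+3\epsilon$. For small $\epsilon$ this has probability $o(1)$.
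\end{proof}

\subsection{Estimates at the point $\tau$}

From now on Assumptions \ref{ass} and \ref{ass:D} are in force.

\begin{proposition}[Weak local law]\label{prop:weak}
There are a constant $\Lambda$ and an event $\Xi\subset\cG$, invariant under permutations within communities, such that $\P(\Xi)\to1$ and the following hold for $R=R(\tau)$.
\begin{enumerate}[(1)]
\item The $i$-free event $\Xi_i:=\{\P_i(\Xi)>0\}$ satisfies $\P(\Xi_i\setminus\Xi)\le C/N$.
\item On $\Xi$ we have $|\tau|\le\Lambda$, $R\ge1/\Lambda$ and $1/Y(\tau)\le\fm+o(1)$. The numbers $R_{ii}$, $Y_a(\tau)$ and $\fm_a$ lie in $[1/\Lambda,\Lambda]$.
\item There are random variables $1\le\beta_i\le N^{1/100}$ with $\E[1_\Xi\beta_i^2]\le C$ such that, on $\Xi$,
\[
\|Re_i\|^2\le N^{1/3}\beta_i,\qquad0\le\tau-\tau^{(i)}\le\beta_i/N,\qquad|Y(\tau)-Y^{(i)}(\tau^{(i)})|\le\theta^2\beta_i .
\]
\item $\E[1_\Xi\av{|R_{ik}|^3}_k]\le C/N$ for every $i$.
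\end{enumerate}
\end{proposition}

We have $\Xi\subset\Xi_i$ almost surely. If $X$ is $i$-free and bounded by a number $B$ on $\Xi$, then it is bounded by $B$ on $\Xi_i$. Hence (1) implies
\begin{equation}\label{eq:transfer}
\E[1_{\Xi_i}|X|]\le\E[1_\Xi|X|]+CB/N .
\end{equation}

\begin{proof}
\emph{Step 1: the degree event.} For $\mathfrak d\in[L_0-2c_0,L_0-c_0]$ let $\Omega:=\{\|H\|\le C_0,\ \max_jD_j\le\mathfrak d\}$, and let $\Omega_i\supset\Omega$ be the same event for $H^{(i)}$. On $\Omega_i\setminus\Omega$, either $\|H\|>C_0$, or $D_i>\mathfrak d$, or
\[
D_j-H_{ij}^2\fm_i\le\mathfrak d<D_j\quad\text{for some }j .
\]
The last case forces $L_0-2c_0<D_j\le L_0$, and it occurs for a set of $\mathfrak d$ of length at most $H_{ij}^2\fm_i$. Summing over $i,j$ and using Assumption \ref{ass:D}, we get $\int\sum_i\P(\Omega_i\setminus\Omega)\,\mathrm d\mathfrak d=o(1)$. Fix $\mathfrak d$ for which the integrand is at most $1$. By symmetry, $\P(\Omega_i\setminus\Omega)\le C/N$ for every $i$. Also $\P(\Omega)\to1$.

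We define $\Xi$ as the part of $\Omega\cap\cG$ on which the conclusions of Steps 2 and 3 hold. These steps discard only the complement of a high probability event. Since $\Xi_i\subset\Omega_i$, part (1) follows.

\emph{Step 2: continuity argument.} Let $\Lambda_0:=3/c_0$, and let $E_1$ be the least $E\ge\tau$ with $\max_jR_{jj}(E)\le\Lambda_0$. Then \eqref{eq:step} holds on $[E_1,2N]$, with errors at most $\epsilon_N=o(1)$. By \eqref{eq:convex}, $E_1\ge L_0-\epsilon_N$.

At $E=2N$ we have $x<\fm$. If $x\le\fm$ and $x_a=\fm_a$ for some $a$, then $\Theta_a(x)\le L_0$. By continuity, $x\le\fm$ as long as $E>L_0+\epsilon_N$. For $E\le L_0+\epsilon_N$, \eqref{eq:convex} gives $x=\fm+o(1)$. In both cases $x\le(1+o(1))\fm$, so on $\Omega$ we obtain $1/R_{ii}(E_1)\ge c_0-o(1)$. This forces $E_1=\tau$. Together with $\|H\|\le C_0$, it proves (2).

\emph{Step 3: delocalization.} For $n=2,3$ put $\beta_{n,i}:=N(R^n)_{ii}/\tr R^n$. By \eqref{eq:schur},
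\[
(R^2)_{ii}=R_{ii}^2\big(1+\|R^{(i)}\h\|^2\big),\qquad(R^3)_{ii}=R_{ii}^2\|(R^{(i)})^{3/2}\h\|^2+(R^2)_{ii}^2/R_{ii}.
\]
Since $(\tr R^2)^2\le\tr R\,\tr R^3\le CN\tr R^3$, this yields
\begin{equation}\label{eq:beta}
\beta_{2,i}\le C+\frac{CN\|R^{(i)}\h\|^2}{\tr R^2},\qquad\beta_{3,i}\le C\beta_{2,i}^2+\frac{CN\|(R^{(i)})^{3/2}\h\|^2}{\tr R^3}.
\end{equation}
From $R^{(i)}\le R$ and $R^{(i)}e_j=Re_j-(R_{ij}/R_{ii})Re_i$ we get
\begin{equation}\label{eq:col}
\|(R^{(i)})^{n/2}e_j\|^2\le C\big((R^n)_{jj}+(R^n)_{ii}\big),\qquad\tr(R^{(i)})^n\le\tr R^n .
\end{equation}
Round $\tau$ up to the grid and apply \eqref{eq:LD} with $v_j=(R^{(i)})^{n/2}e_j$. The two fractions in \eqref{eq:beta} are then at most $C\omega^2(q^{-2}\max_j\beta_{n,j}+N^{2\epsilon})$. We take the maximum over $i$ and absorb the first term. This gives $\beta_{2,i},\beta_{3,i}\le N^{1/200}$.

\emph{Step 4: removing a vertex.} Since $\tr(R^{(i)})^2\le\tr R^2$, we have $\tau^{(i)}\le\tau$. Convexity of $X\mapsto\tr X^n$ on nonnegative matrices gives $\tr R^n-\tr(R^{(i)})^n\le n(R^{n+1})_{ii}/R_{ii}$. For $n=3$, with $\|R\|\le N^{2/3}$ and Step 3, this shows that $\tr(R^{(i)})^3\ge\frac12\tr R^3$. By convexity of $E\mapsto\tr R^{(i)}(E)^2$,
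\[
2(\tau-\tau^{(i)})\tr(R^{(i)})^3\le\tr R^2-\tr(R^{(i)})^2\le2(R^3)_{ii}/R_{ii}.
\]
Thus $\tau-\tau^{(i)}\le C\beta_{3,i}/N\ll\eta$. In particular the $i$-free matrix $\widetilde R:=R^{(i)}(\tau^{(i)})$, which commutes with $R^{(i)}$, satisfies $R^{(i)}\le\widetilde R\le2R^{(i)}$. Moreover,
\[
|Y(\tau)-Y^{(i)}(\tau^{(i)})|\le C(R^2)_{ii}/N+CN^{1/3}(\tau-\tau^{(i)}).
\]
So the three inequalities in (3) hold with $\beta_i:=C(1+\beta_{2,i}+\beta_{3,i})$.

\emph{Step 5: moments.} In \eqref{eq:beta} we may replace $R^{(i)}$ by $\widetilde R$ and $\tr R^n$ by $\tr\widetilde R^n$. We then bound $1_\Xi$ by $1_{\Xi_i}$, apply \eqref{eq:ros}, return to $\Xi$ by \eqref{eq:transfer}, and use \eqref{eq:col}. For $\mu_2:=\max_i\E[1_\Xi\beta_{2,i}^4]$ and $\mu_3:=\max_i\E[1_\Xi\beta_{3,i}^2]$ this gives
\[
\mu_2\le C+Cq^{-6}\mu_2,\qquad\mu_3\le C+C\mu_2+Cq^{-2}\mu_3 .
\]
This proves (3). Finally, on $\Xi$ and for $k\ne i$, Step 4 and the resolvent identity give
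\[
|R_{ik}|\le C|(\widetilde R\h)_k|+\theta,\qquad|\widetilde R_{jk}|\le|R_{jk}|+C|R_{ik}|+\theta .
\]
The same procedure, with exponent $3$ in \eqref{eq:ros}, shows that $\mu:=\max_i\E[1_\Xi\av{|R_{ik}|^3}_k]$ satisfies $\mu\le C/N+C\mu/q$. This proves (4).
\end{proof}

\section{Construction of the random edge}\label{sec:edge}

\subsection{The centered cavity recursion}

Let $\mathcal Y:=[1/(2\Lambda),2\Lambda]^K$ and $J:=[0,4\Lambda]$. Fix a smooth $\varphi:\R\to J$, constant near $\pm\infty$, with $\varphi(u)=1/u$ on $[1/(3\Lambda),3\Lambda]$. For $y\in\mathcal Y$ put $\varphi_a(t):=\varphi(y_a-t)$, and consider the system
\begin{equation}\label{eq:BP}
g_{ij}=\varphi_i\Big(\sum_{k\ne j}W_{ik}g_{ki}\Big),\qquad1\le i,j\le N .
\end{equation}
We show in Appendix \ref{app} that it has a unique solution on $\cG$. We set $g_i=g_i(y):=g_{ii}$ on $\cG$, and $g_i:=1/y_i$ otherwise. The $i$-free numbers $g_j^{(i)}$, $j\ne i$, are defined by the same rule from the matrix $W$ with row and column $i$ set to zero. Let
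\[
t_i:=\sum_jW_{ij}g_j^{(i)},\qquad\hat g_i:=\varphi_i(t_i),\qquad\Gamma_a(y):=\frac1N\sum_{i\in V_a}g_i,\qquad\bar\Gamma:=\E\Gamma .
\]
Note that $\E_it_i=0$ and $\E_it_i^2\le Cq^{-2}$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:BP}
The following hold uniformly in $y,y'\in\mathcal Y$.
\begin{enumerate}[(1)]
\item $\av{|g_j(y)-g_j(y')|^2}\le C|y-y'|^2$, and likewise for $g^{(i)}$. The function $\Gamma(y)-\pi/y$ has supremum and Lipschitz constant $o(1)$.
\item On $\cG$, $\sum_j|g_j-g_j^{(i)}|\le N^{o(1)}$ and $\sum_i|g_j-g_j^{(i)}|^2\le C$.
\item $\E\sup_y|g_i-\hat g_i|\le N^{-1+o(1)}$.
\item With high probability $\sup_y|\Gamma-\bar\Gamma|\le N^{-2/5}$. For each deterministic $1$-Lipschitz $f$, we have $|\E_if(t_i)-\E f(t_i)|\le N^{-2/5}$ with high probability.
\item For bounded deterministic $v\in\R^K$,
\[
\Big\|Q_i\Big(\sum_jv_jg_j-\sum_{j,k}v_jy_j^{-2}y_k^{-1}W_{jk}\Big)\Big\|_{L^2}\le\omega^Cq^{-2}.
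\]
\end{enumerate}
\end{lemma}

\subsection{Linearization and the critical point}

Let $\mathcal C^n$ be the space of $K$-tuples $\phi=(\phi_a)$ of $C^n$ functions on $J$. For $\iota=1,2$ put $f^{[\iota]}_a:=(\phi_a\circ\varphi_a)\,\varphi_a^\iota$. Let $t_a$ have the law of $t_i$, $i\in V_a$. Let $(H_{ab},W_{ab})$ be independent of $t_a$, with the law of $(H_{ij},W_{ij})$ for distinct $i\in V_a$, $j\in V_b$. Define
\[
(\cT_1\phi)_b(x):=\sum_a|V_a|\,\E\big[H_{ab}f_a^{[1]}(t_a+W_{ab}x)\big],\qquad
(\cT_2\phi)_b(x):=\sum_a|V_a|\,\E\big[W_{ab}f_a^{[2]}(t_a+W_{ab}x)\big].
\]
These functions vanish at $x=0$. Since $N\E|H_{ab}W_{ab}|\le C/q$ and $N\E W_{ab}^2\le C/q^2$, differentiation in $x$ gives
\[
\|\cT_\iota\|_{\mathcal C^n\to\mathcal C^n}\le C_nq^{-\iota},\qquad n\ge1 .
\]
Let $\one^a\in\mathcal C^n$ be the tuple of constants $(\delta_{ab})_b$. We define
\[
\phi^a:=(1-\cT_2)^{-1}\one^a,\qquad\cA_{ab}(y):=\pi_b\,\E\big[\phi_b^a(\varphi_b(t_b))\,\varphi_b(t_b)^2\big],\qquad\cA_0(y):=\diag(\pi/y^2).
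\]
Then $\phi^a=\one^a+O(q^{-2})$ in every $\mathcal C^n$, and $\cA=\cA_0+O(q^{-2})$.

By Lemma \ref{lem:BP}(1), $\|t_i(y)-t_i(y')\|_{L^2}\le C|y-y'|/q$. So $\cT_2$, as an operator from $\mathcal C^{2}$ to $\mathcal C^1$, is Lipschitz in $y$ with constant $O(q^{-2})$. By the resolvent identity, the same is true of $\phi^a\in\mathcal C^1$. Hence $\cA-\cA_0$ has Lipschitz constant $O(1/q)$.

Let $\rho_0(y)$ be the Perron eigenvalue of $S\cA_0(y)$. It is simple and has negative partial derivatives. Let $\rho(y)$ be the nearby real eigenvalue of $S\cA(y)$, and let $l(y)$ be its left eigenvector, normalized by $l^T\one=1$. The entries of $l$ and $Sl$ are bounded below, and $\rho-\rho_0$ has Lipschitz constant $o(1)$.

\begin{lemma}\label{lem:crit}
The map $\mathcal H(y,E):=\big(y+S\bar\Gamma(y)-E\one,\ \rho(y)-1\big)$ is uniformly bi-Lipschitz on a fixed neighborhood of $(1/\fm,L_0)$. It has a unique zero $(y_*,L)$ there, and $|y_*-1/\fm|\le Cq^{-2}+N^{-1+o(1)}$.
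\end{lemma}

\begin{proof}
Up to a map with Lipschitz constant $o(1)$, $\mathcal H$ equals $(y+S(\pi/y)-E\one,\rho_0(y)-1)$. By \eqref{eq:pr}, the latter vanishes at $(1/\fm,L_0)$, where $p$ and $r$ are the left and right Perron vectors of $S\cA_0$. Its differential there is invertible. Indeed, $(1-S\cA_0)\dot y=\dot E\one$ forces $\dot E=0$ and $\dot y\in\R r$, and the derivative of $\rho_0$ along $r$ is negative.

Next, $|\E t_i^3|+\E t_i^4\le Cq^{-4}$ and $\E t_i^2=\sum_j\E W_{ij}^2\,\E(g_j^{(i)})^2$. Taylor expansion and Lemma \ref{lem:BP}(2),(3) give
\begin{equation}\label{eq:Gexp}
\bar\Gamma_a(y)=\frac{\pi_a}{y_a}+\frac1N\sum_{i\in V_a}\sum_j\frac{\E W_{ij}^2}{y_i^3y_j^2}+O\big(q^{-4}+N^{-1+o(1)}\big).
\end{equation}
So $|\mathcal H(1/\fm,L_0)|\le Cq^{-2}+N^{-1+o(1)}$, and the contraction principle completes the proof.
\end{proof}

We define the \emph{random edge} by
\begin{equation}\label{eq:hL}
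\hL:=l(y_*)^T\big(y_*+S\Gamma(y_*)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Since $y_*+S\bar\Gamma(y_*)=L\one$, we have $\E\hL=L$. Multiplying the same equation by $p^T$ and using \eqref{eq:Gexp} and \eqref{eq:convex}, we obtain \eqref{eq:L}. Both $y_*-1/\fm$ and $Sl(y_*)-r$ are $O(1/q)$. Hence Lemma \ref{lem:BP}(5) gives
\begin{equation}\label{eq:infl}
\|Q_i(\hL-\cX)\|_{L^2}\le\frac{\omega^C}{Nq^2},\qquad\|Q_i\hL\|_{L^2}\le\frac C{Nq}.
\end{equation}
Now apply \eqref{eq:ES}.
\end{proof}

\section{Proof of the self-consistent equation at the edge}\label{sec:sce}

\subsection{Preliminaries}

We do not yet know the values of $\tau$ and $Y(\tau)$. We therefore integrate over deterministic parameters $(E,y)\in[-2\Lambda,2\Lambda]\times\mathcal Y$ and keep those that are close to $(\tau,Y(\tau))$. Let $\nu$ be one of the measures
\[
\nu_1:=\eta^{-1}\mathrm dE\otimes\theta^{-K}\mathrm dy,\qquad\nu_2:=\eta^{-1}\mathrm dE\otimes\delta_{y_*}.
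\]
Put $\tE:=\int\mathrm d\nu\,\E$, and let $\|\cdot\|_n$ be the corresponding $L^n$ norm. For fixed $M\ge2$ let
\[
\chi=\chi^M:=1_\Xi\,1\big(|E-\tau|\le M\eta,\ |y-Y(\tau)|\le M\theta\big),\qquad\chi_i:=1(\E_i\chi>0).
\]
Constants may depend on $M$ unless we say otherwise. By Proposition \ref{prop:weak}(3), we have $\chi\le\chi_i$, $1_\Xi\chi_i\le\chi^{M+1}$ and $\int\chi_i\,\mathrm d\nu\le C1_{\Xi_i}$. So, as in \eqref{eq:transfer}, if $X$ is $i$-free and $\chi|X|\le B$, then
\begin{equation}\label{eq:transfer2}
\chi_i|X|\le B,\qquad\tE[\chi_i|X|]\le\tE[\chi^{M+1}|X|]+CB/N .
\end{equation}
The total mass of $\nu$ is polynomial in $N$. Hence a bound that has high probability for each $(E,y)$ may be used under $\tE$.

We take $z=E+\gamma\eta w$ and $z'=E+\gamma\eta w'$, with $w,w'$ in a fixed compact subset of $\C\setminus\R$. We write $R=R(z)$ and
\[
\delta:=Y(z)-y,\qquad\Delta_i:=R_{ii}-g_i(y),\qquad T_{ab}(z,z'):=\frac1{N^2}\sum_{j\in V_a}\sum_{k\in V_b}R_{jk}(z)R_{jk}(z').
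\]
When $\chi=1$, we have $|z-\lambda_j|\asymp\tau-\lambda_j$ for all $j$. Therefore
\begin{equation}\label{eq:basic}
\|Rv\|\asymp\|R(\tau)v\|,\qquad|R_{jk}-R_{jk}(\tau)|\le C\theta\sqrt{\beta_j\beta_k},\qquad|\delta|\le C\theta,\qquad|T|\le C\theta^2 .
\end{equation}
The last identity in \eqref{eq:schur} and Lemma \ref{lem:BP}(2) then give
\begin{equation}\label{eq:minor}
|m-m^{(i)}|+\av{|\Delta_j-\Delta_j^{(i)}|}_j+\frac1{N^2}\sum_{j,k}|R_{jk}-R_{jk}^{(i)}|\le C\theta^2\beta_i,\qquad|T-T^{(i)}|\le\frac{C\beta_i}N .
\end{equation}
The first identity in \eqref{eq:schur} can be written as
\[
\frac1{R_{ii}}=y_i-t_i-u_i,\qquad u_i:=Z_i-\delta_i^{(i)}+U_i,\qquad U_i:=\sum_jW_{ij}\Delta_j^{(i)} .
\]
If $\chi=1$ and $|u_i|\le1/(3\Lambda)$, then $\hat g_i=1/(y_i-t_i)$. Since $R_{ii}$ and $\hat g_i$ are bounded, we conclude that, whenever $\chi=1$,
\begin{equation}\label{eq:taylor}
R_{ii}-\hat g_i=\hat g_i^2u_i+O\big(|u_i|\wedge|u_i|^2\big)=\hat g_i^2u_i+\hat g_i^3u_i^2+O\big(|u_i|^2\wedge|u_i|^3\big).
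\end{equation}

\begin{lemma}\label{lem:apriori}
We have $\mathcal D^2:=\E[1_\Xi\av{|R_{ii}(\tau)-g_i(Y(\tau))|^2}]\le C\theta^2$. Moreover,
\begin{gather}
\|\chi_iZ_i\|_3+\|\chi\Delta_i\|_2\le C\theta,\qquad\|\chi_iU_i\|_2\le C\theta/q,\qquad\big\|\chi_i\|R^{(i)}\h\|^2\big\|_2\le CN^{1/3},\notag\\
\big\|\chi\big(\Delta_i-y_i^{-2}(Z_i-\delta_i^{(i)})\big)\big\|_2=o(\theta).\label{eq:first}
\end{gather}
\end{lemma}

\begin{proof}
Two applications of \eqref{eq:ros} give $\E_i|Z_i|^3\le CN^{-2}\sum_{j,k}|R_{jk}^{(i)}|^3$. The bound on $Z_i$ follows from \eqref{eq:transfer2}, the inequality $|R^{(i)}_{jk}|\le|R_{jk}|+C|R_{ik}|$, \eqref{eq:basic} and Proposition \ref{prop:weak}(3),(4). The bound on $R^{(i)}\h$ follows likewise from \eqref{eq:ros} with $n=4$ and \eqref{eq:col}.

When $\chi^{M+1}=1$, \eqref{eq:basic} and Lemma \ref{lem:BP}(1) show that
\[
\av{|\Delta_j|^2}^{1/2}=\av{|R_{jj}(\tau)-g_j(Y(\tau))|^2}^{1/2}+O\big(\theta\av{\beta_j^2}^{1/2}\big).
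\]
Since $\E_i|U_i|^2\le Cq^{-2}\av{|\Delta_j^{(i)}|^2}_j$, we get $\|\chi_iU_i\|_2\le C(\mathcal D+\theta)/q$ from \eqref{eq:transfer2} and \eqref{eq:minor}. Then \eqref{eq:taylor} and Lemma \ref{lem:BP}(3) give $\|\chi\Delta_i\|_2\le C\theta+C\mathcal D/q$. For $\nu=\nu_1$ we have $\int\chi\,\mathrm d\nu\ge c1_\Xi$, so $\mathcal D\le C\theta+C\mathcal D/q$. This proves the bound on $\mathcal D$, and hence those on $U_i$ and $\Delta_i$ for both measures.

Finally, $|u_i|^2\wedge|u_i|^3\le C(|Z_i|^3+\theta^3+|U_i|^2)$ when $\chi=1$, so
\begin{equation}\label{eq:cubic}
\tE\big[\chi(|u_i|^2\wedge|u_i|^3)\big]=o(\theta^2).
\end{equation}
As $\|\chi_i(\hat g_i-1/y_i)\|_6\to0$, \eqref{eq:first} follows from \eqref{eq:taylor}.
\end{proof}

\begin{definition}
A function $F$ of $(H,E,y)$ is \emph{admissible} if $|F|\le C\chi$ and $\av{\|Q_iF\|_2^2}\le C\theta^2$.
\end{definition}

An admissible $F$ stays admissible when multiplied by a bounded function of $(E,y)$. The same holds for a bounded Lipschitz function of a variable $X$, provided that $\av{\|\chi(X-X^{(i)})\|_2^2}\le C\theta^2$ for some $i$-free $X^{(i)}$.

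We will often use the following \emph{replacement rule}. The variables $Q_iF$, $\chi(\hat g_i-1/y_i)$, $\chi(g_i-1/y_i)$ and $\chi(R_{ii}-1/y_i)$ are $O(\chi_i)$ and tend to zero in $L^2$, hence in $L^6$, on average over $i$. By H\"older's inequality they are negligible when multiplied by a variable bounded in $L^2$ and a variable bounded in $L^3$.

\subsection{Averaging over one row}

Let $f$ be deterministic with bounded derivatives. Integrating over $H_{ij}$ first, we find
\[
N\E_i[H_{ij}f(t_i)]=\E_i\,k\big(t_i-W_{ij}g_j^{(i)},\,g_j^{(i)}\big),\qquad k(t,x):=N\E\big[H_{ij}\big(f(t+W_{ij}x)-f(t)\big)\big].
\]
The function $k$ is Lipschitz with constant $C\|f\|_{C^2}/q$. Deleting $W_{ij}g_j^{(i)}$ from its first argument costs $O(1/N)$. We then apply Lemma \ref{lem:BP}(4) for $x$ in a fine grid of $J$. Thus, with high probability, for distinct $i\in V_a$ and $j\in V_b$,
\begin{equation}\label{eq:row1}
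N\E_i[H_{ij}f(t_i)]=N\E[H_{ab}f(t_a+W_{ab}x)]\Big|_{x=g_j^{(i)}}+O\big(N^{-2/5}\|f\|_{C^2}\big).
\end{equation}
The same holds with $W_{ij},W_{ab}$ in place of $H_{ij},H_{ab}$. Integrating over two entries first, we get for distinct $i,j,k$ with $k\in V_{b'}$
\begin{equation}\label{eq:row2}
N^2\E_i[H_{ij}H_{ik}f(t_i)]=k_{abb'}\big(g_j^{(i)},g_k^{(i)}\big)+O\big(N^{-2/5}\|f\|_{C^3}\big).
\end{equation}
Here $k_{abb'}(x,x'):=N^2\E[H_{ab}H'_{ab'}f(t_a+W_{ab}x+W'_{ab'}x')]$, and $(H',W')$ is an independent copy. This kernel vanishes when $xx'=0$, so $\|k_{abb'}\|_{C^{10}}\le Cq^{-2}\|f\|_{C^{12}}$.

\subsection{An isotropic estimate}

Let $v\in\R^N$ be a deterministic unit vector. Put
\[
x:=Rv,\qquad x^{(i)}:=R^{(i)}v,\qquad X_i:=\sum_jH_{ij}x_j^{(i)},\qquad\cN^2:=\theta^2+\frac1N\E\big[1_\Xi\|R(\tau)v\|^2\big].
\]

\begin{lemma}\label{lem:iso}
Let $F$ be admissible, $\|\psi\|_{\mathcal C^2}\le1$ and $\phi:=(1-\cT_1)^{-1}\psi$. Uniformly in $v$ and $\psi$,
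\begin{equation}\label{eq:iso}
\big|\tE\big[F\av{\psi_i(g_i)x_i-\phi_i(g_i)R_{ii}v_i}\big]\big|\le C\av{\tE|X_iQ_iF|}+o(\theta\cN)=O(\theta\cN),
\end{equation}
where $C$ does not depend on $M$. Consequently, if $\psi_{ab}$ are bounded in $C^{10}(J^2)$, then
\begin{equation}\label{eq:iso2}
\tE\Big[\frac F{N^2}\sum_{j,k}\psi_{jk}(g_j,g_k)R_{jk}\Big]=O(\theta^2).
\end{equation}
The functions $\psi$ may depend on $y$.
\end{lemma}

\begin{proof}
By \eqref{eq:schur}, $x_i=R_{ii}(v_i+X_i)$ and $x-x^{(i)}=(x_i/R_{ii})Re_i$. When $\chi^{M+1}=1$ this gives
\begin{equation}\label{eq:xminor}
\av{|x_j-x_j^{(i)}|}_j\le C\theta\beta_i^{1/2}|x_i|,\qquad\av{\|x^{(i)}\|^2}\le C\|x\|^2 .
\end{equation}
We always have $\E_i|X_i|^2\le C\|x^{(i)}\|^2/N\le CN^{1/3}$. So \eqref{eq:transfer2} yields $\av{\|\chi_iX_i\|_2^2}\le C\cN^2$, which proves the last bound in \eqref{eq:iso}.

Write $f_i:=f_i^{[1]}(t_i)$. By \eqref{eq:first} and Lemma \ref{lem:BP}(3),
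\[
\phi_i(g_i)R_{ii}=f_i+\phi_i(1/y_i)y_i^{-2}(Z_i-\delta_i^{(i)})+o(\theta)\quad\text{in }L^2\text{ on }\{\chi=1\}.
\]
Multiply by $FX_i$ and average. In the middle term we may replace $F$ by $\E_iF$. That term then vanishes, because $\E_iX_i=\E_i[Z_iX_i]=0$. In the first term we write $F=\E_iF+Q_iF$. Hence
\[
\tE\big[F\av{\phi_i(g_i)(x_i-R_{ii}v_i)}\big]=\av{\tE[F\,\E_i(f_iX_i)]}+\av{\tE[f_iX_iQ_iF]}+o(\theta\cN).
\]
We evaluate $\E_i(f_iX_i)$ by \eqref{eq:row1}, with total error $O(N^{-2/5}\cN)$. Replacing $g_j^{(i)}$ by $g_j$ costs $N^{-1/2+o(1)}\cN$, by Lemma \ref{lem:BP}(2) and the Schwarz inequality. Replacing $x_j^{(i)}$ by $x_j$ costs $O(\theta\cN/q)$ by \eqref{eq:xminor}, because the kernel is $O(1/q)$. So the first term on the right equals $\tE[F\av{(\cT_1\phi)_j(g_j)x_j}]+o(\theta\cN)$. This proves \eqref{eq:iso}.

For \eqref{eq:iso2}, suppose first that $\psi_{jk}(g_j,g_k)=\psi_j(g_j)\widetilde\psi_k(g_k)$. By Lemma \ref{lem:BP}(2), $F\widetilde\psi_k(g_k)$ is admissible. We apply \eqref{eq:iso} to it with $v=e_k$, for which $\cN\le C\theta$, and average over $k$. This gives the bound $C\theta^2\|\psi\|_{\mathcal C^2}\|\widetilde\psi\|_{\mathcal C^1}$. In general, extend $\psi_{ab}$ to a periodic $C^{10}$ function and sum its Fourier series.
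\end{proof}

\subsection{Expansion to second order}

\begin{proposition}\label{prop:sce}
Let $F$ be admissible and $T=T(z,z)$. For each $a$,
\begin{multline}\label{eq:sce}
\tE\big[F\,\big(m(z)-\Gamma(y)+\cA(y)\delta\big)_a\big]\\
=\tE\Big[F\Big(\frac{\pi_a}{y_a^3}\big(\delta_a^2+2(STS)_{aa}\big)-\frac{(ST)_{aa}}{y_a}+\frac1{y_a^2N}\sum_{i\in V_a}Z_i\Big)\Big]+o(\theta^2).
\end{multline}
In particular, the left side is $O(\theta^2)$.
\end{proposition}

\begin{proof}
We write $X\simeq X'$ if $\tE[F(X-X')]=o(\theta^2)$. Let $\phi=\phi^a$ and $f_i:=f_i^{[2]}(t_i)$. By \eqref{eq:taylor}, \eqref{eq:cubic} and Lemma \ref{lem:BP}(3),
\begin{equation}\label{eq:four}
\av{\phi_i(g_i)\Delta_i}\simeq\av{f_iU_i}-\av{f_i\delta_i^{(i)}}+\av{f_iZ_i}+\av{\phi_i(\hat g_i)\hat g_i^3u_i^2}.
\end{equation}
We treat the four terms in turn. Recall that $\phi=\one^a+O(q^{-2})$.

\emph{First term.} Since $\av{\tE|U_iQ_iF|}\le C\theta^2/q$, we have $\av{f_iU_i}\simeq\av{\E_i(f_iU_i)}$. We apply \eqref{eq:row1} for $W_{ij}$. We then remove the superscripts $(i)$ by Lemma \ref{lem:BP}(2) and \eqref{eq:minor}. This costs $o(\theta^2)$, because the kernel is $O(q^{-2})$. Thus
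\[
\av{f_iU_i}\simeq\av{(\cT_2\phi)_j(g_j)\Delta_j}.
\]
As $\phi-\cT_2\phi=\one^a$, moving this term to the left side of \eqref{eq:four} leaves $m_a-\Gamma_a$ there.

\emph{Second term.} We have $\tE[F\delta_i^{(i)}Q_if_i]=\tE[(Q_iF)\delta_i^{(i)}Q_if_i]$, which is $O(\theta^2/q)$ on average. So by Lemma \ref{lem:BP}(4) we may replace $f_i$ by $\E f_i=y_a^{-2}1(i\in V_a)+o(1)$. By \eqref{eq:schur},
\[
\delta_i^{(i)}=\delta_i+\frac1{NR_{ii}}\sum_jS_{ij}R_{ij}^2 .
\]
The last term is $O(\theta^2\beta_i)$, and in it we may replace $1/R_{ii}$ by $y_i$. By the definition of $\cA$,
\[
\av{f_i\delta_i^{(i)}}\simeq(\cA\delta)_a+y_a^{-1}(ST)_{aa}.
\]

\emph{Third term.} Put $\bar f_i:=y_a^{-2}1(i\in V_a)$. By the replacement rule and $\E_iZ_i=0$,
\[
\av{(f_i-\bar f_i)Z_i}\simeq\av{\E_i(f_iZ_i)}.
\]
We apply \eqref{eq:row2}, whose error contributes $O(N^{-2/5}\theta)$. We remove the superscripts as before and add the terms $j=k$, which contribute $O(1/N)$. What remains is $q^{-2}$ times an expression of the form \eqref{eq:iso2}. Hence $\av{f_iZ_i}\simeq\av{\bar f_iZ_i}$.

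\emph{Fourth term.} By Lemma \ref{lem:apriori} we may drop $U_i$ from $u_i$. By the replacement rule we may replace the prefactor by $y_a^{-3}1(i\in V_a)$, and $F$ by $\E_iF$. When $\chi=1$ and $i\in V_a$, \eqref{eq:minor} gives
\[
\E_i(Z_i-\delta_i^{(i)})^2=(\delta_i^{(i)})^2+\frac2{N^2}\sum_{j\ne k}S_{ij}S_{ik}(R_{jk}^{(i)})^2=\delta_a^2+2(STS)_{aa}+o(\theta^2).
\]
This proves \eqref{eq:sce}. The last claim follows from \eqref{eq:basic} and $\tE[FZ_i]=\tE[Z_iQ_iF]$.
\end{proof}

\section{Proof of Tracy--Widom limit}\label{sec:TW}

\subsection{Location of the edge}

Fix a smooth even $\zeta:\R\to[0,1]$ that equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. Let
\[
G=G_M:=1_\Xi\,\zeta\Big(\frac{E-\tau}{M\eta}\Big)\zeta\Big(\frac{|y-Y(\tau)|}{M\theta}\Big).
\]
Define $G^{(i)}$ by the same formula with $\Xi_i$, $\tau^{(i)}$ and $Y^{(i)}(\tau^{(i)})$. By Proposition \ref{prop:weak},
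\begin{equation}\label{eq:G}
1_\Xi|G-G^{(i)}|\le C\theta M^{-1}\beta_i\chi^{M+1},\qquad\tE[1_{\Xi^c}G^{(i)}]=O(1/N),
\end{equation}
where $C$ does not depend on $M$. In particular, $G$ is admissible. We will also use the bounded Lipschitz function $\kappa(u):=\bar u/(1+|u|)$ on $\C$.

\begin{lemma}\label{lem:tight}
We have $Y(\tau)-y_*=O_\P(\theta)$ and $\tau-\hL=O_\P(\eta)$.
\end{lemma}

\begin{proof}
Since $Sm=z\one-y-\delta$, the vector $l=l(y)$ satisfies
\begin{equation}\label{eq:proj}
l^TS(m-\Gamma+\cA\delta)=z-l^T(y+S\Gamma)+(\rho(y)-1)\,l^T\delta .
\end{equation}
Take $\nu=\nu_1$ and $w=\ii$. Apply Proposition \ref{prop:sce} with $F=G\operatorname{sgn}(\rho(y)-1)(Sl)_a$, sum over $a$ and take imaginary parts. This gives $\tE[G\,|\rho(y)-1|\,l^T\im\delta]=O(\theta^2)$. When $\chi=1$,
\[
l^T\im\delta\ge-c\sum_a\im m_a=c\gamma\eta N^{-1}\tr RR^*\ge c\theta .
\]
Since $\rho$ is Lipschitz, we conclude that $\E[1_\Xi|\rho(Y(\tau))-1|]\le C\theta$. By Lemmas \ref{lem:apriori} and \ref{lem:BP}(4),
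\begin{equation}\label{eq:mtau}
m(\tau)=\bar\Gamma(Y(\tau))+O_\P(\theta).
\end{equation}
These two facts say that $\mathcal H(Y(\tau),\tau)=O_\P(\theta)$.

In particular $\rho_0(Y(\tau))\to1=\rho_0(1/\fm)$ in probability. Since $Y(\tau)\ge1/\fm-o(1)$ and $\rho_0$ is strictly decreasing in each variable, $Y(\tau)-1/\fm\to0$ in probability. Then also $\tau-L_0\to0$. Lemma \ref{lem:crit} now gives the first claim.

Next take $\nu=\nu_2$, so that \eqref{eq:proj} equals $z-\hL$. Put $u:=(E-\hL)/(\gamma\eta)$. By \eqref{eq:infl}, $G\kappa(u)$ is admissible. The real part of Proposition \ref{prop:sce} gives $\tE[Gu^2/(1+|u|)]\le C$. Hence $|\tau-\hL|/\eta$ has bounded expectation on the event $\Xi\cap\{|Y(\tau)-y_*|\le M\theta/2\}$. The probability of this event is close to $1$ for large $M$.
\end{proof}

Let $n(z):=\bar\Gamma(y_*)-m(z)$ and
\[
\fs(z):=\frac\gamma\theta\sum_an_a(z),\qquad s_N(w):=\fs(\hL+\gamma\eta w).
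\]
Up to a real constant, $s_N(w)=\sum_j(x_j-w)^{-1}$ with $x_j:=(\lambda_j-\hL)/(\gamma\eta)$. By \eqref{eq:mtau} and Lemma \ref{lem:tight}, $\fs(\tau)=O_\P(1)$. The definition of $\tau$ gives $\fs(\tau+\ii\eta)=\fs(\tau)+O(1)$. On each compact subset of $\C_+$, a Nevanlinna function is bounded by a constant times its modulus at any point of that set. Hence $s_N$ is tight for locally uniform convergence. This convergence implies vague convergence of the point measures, so all limit points are particle-generated.

\subsection{Loop equations}

In this subsection $\nu=\nu_2$ and $\cA_0=\diag(\pi\fm^2)$. We write $s^E(w):=\fs(E+\gamma\eta w)=s_N(u+w)$, with $u$ as above. We first reduce the right side of \eqref{eq:sce} to scalar quantities.

\begin{lemma}\label{lem:scalar}
We have $\chi\,(\delta/\theta-\gamma^{-1}s^E(w)\,r)\to0$ in measure. For admissible $F$, locally uniformly in $w,w'$,
\begin{equation}\label{eq:T}
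\tE[F\,T(z,z')]=\frac{\theta^2}{\gamma^2}\,\tE\Big[F\,\frac{s^E(w)-s^E(w')}{w-w'}\Big]\,pp^T+o(\theta^2).
\end{equation}
\end{lemma}

\begin{proof}
Put $\xi:=(\cA\delta-n)/\theta$. By \eqref{eq:minor}, $G_{2M}\kappa(\xi_a)$ is admissible. Proposition \ref{prop:sce} and Lemma \ref{lem:BP}(4) then show that $\chi\xi\to0$ in measure. Next, $\delta=(z-L)\one+Sn$, and $\tau-L=o_\P(\theta)$ by Lemma \ref{lem:tight} and Theorem \ref{thm:main}(2). So, in measure on $\{\chi=1\}$,
\[
n=O(\theta),\qquad\delta=Sn+o(\theta),\qquad n=\cA_0Sn+o(\theta).
\]
By \eqref{eq:pr}, $1$ is a simple eigenvalue of $\cA_0S$ with eigenvector $p$. Hence $n=(\sum_an_a)p+o(\theta)$, which proves the first claim.

Let $P_b$ be the coordinate projection onto $V_b$. By \eqref{eq:schur},
\[
\sum_{k\in V_b}R_{ik}(z)R_{ik}(z')=R_{ii}(z)R_{ii}(z')\big(1(i\in V_b)+\h^TR^{(i)}(z)P_bR^{(i)}(z')\h\big).
\]
By Lemma \ref{lem:apriori}, the bracket is $O(N^{1/3})$ in $L^2$ on $\{\chi_i=1\}$. We multiply by $F/N^2$ and sum over $i\in V_a$. We replace $R_{ii}(z)R_{ii}(z')$ by $\fm_a^2$ and $F$ by $\E_iF$, integrate over $\h$, and use \eqref{eq:minor}. This gives $\tE[FT]=\cA_0S\,\tE[FT]+o(\theta^2)$. As $T$ is symmetric, $\tE[FT]$ is a multiple of $pp^T$ up to $o(\theta^2)$. The multiple is found from
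\[
\sum_{a,b}T_{ab}=\frac{\tr R(z)R(z')}{N^2}=\frac{\theta^2}{\gamma^2}\,\frac{s^E(w)-s^E(w')}{w-w'}.\qedhere
\]
\end{proof}

Fix $k\ge1$ and $w,w_1,\dots,w_k\in\C\setminus\R$. For a smooth function $\Phi$ on $\C^k$, evaluated at $(s(w_1),\dots,s(w_k))$, put
\[
\mathcal L\Phi(s):=\big(s(w)^2+s'(w)-w\big)\Phi+2\sum_j\big(\mathcal K(w,w_j)\,\partial_j\Phi+\mathcal K(w,\bar w_j)\,\bar\partial_j\Phi\big).
\]
If $\Phi$ has compact support, this is a bounded continuous function of the Nevanlinna function $s$.

\begin{proposition}\label{prop:loop}
Let $(s,\mathcal Z)$ be a subsequential limit in law of $(s_N,\cX/\sigma)$. Then $\E[\vartheta(\mathcal Z)\mathcal L\Phi(s)]=0$ for every compactly supported $\Phi$ and every bounded Lipschitz $\vartheta$.
\end{proposition}

\begin{proof}
Let $\zeta_1$ be a smooth compactly supported probability density. Put
\[
G':=G_M\,\zeta_1(u)\,\vartheta(\cX/\sigma),\qquad F:=G'\,\Phi(s^E).
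\]
We have $\int\zeta_1(u)^2\,\mathrm d\nu_2\le C$ and $\av{\|Q_i\cX\|_{L^2}^2}=2\sigma^2/N$. With \eqref{eq:G} and \eqref{eq:infl} this gives
\begin{equation}\label{eq:Gprime}
\av{\|Q_iG'\|_2^2}^{1/2}\le C\theta/M+o(\theta),
\end{equation}
where $C$ does not depend on $M$. By \eqref{eq:minor}, $F$ is admissible, and so are $G'\partial_j\Phi$ and $G'\bar\partial_j\Phi$.

Multiply \eqref{eq:sce} by $(Sl(y_*))_a=r_a+o(1)$ and sum over $a$. By \eqref{eq:proj}, the left side is $\gamma\theta^2\tE[F(w+u)]$. On the right we use Lemma \ref{lem:scalar} and $\sum_a\fm_ap_ar_a^2=\sum_a\pi_a\fm_a^3r_a^3=\gamma^3$. The two terms containing $T$ contribute $(s^E)'(w)$ with coefficients $2$ and $-1$. Thus
\begin{equation}\label{eq:loop1}
\gamma\theta^2\,\tE\big[F\big(s^E(w)^2+(s^E)'(w)-w-u\big)\big]+\av{r_i\fm_i^2\,\tE[FZ_i]}=o(\theta^2).
\end{equation}

Let $\Phi^{(i)}$ be $\Phi(s^E)$ computed with $m^{(i)}$ in place of $m$. Since $\E_iZ_i=0$,
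\begin{equation}\label{eq:loop2}
\tE[FZ_i]=\tE\big[(Q_iG')\Phi^{(i)}Z_i\big]+\tE\big[G'(\Phi-\Phi^{(i)})Z_i\big].
\end{equation}
We have $\E_i|Z_i|^2\le CN^{-2}\tr R^{(i)}R^{(i)*}\le C\theta^2|\im\fs^{(i)}(z)|$, and $\fs^{(i)}(z)$ is bounded where $\Phi^{(i)}\ne0$. Also $\tE\chi_i\le CM$. None of these constants depends on $M$. By \eqref{eq:Gprime}, the first term in \eqref{eq:loop2} is therefore at most $C\theta^2M^{-1/2}+o(\theta^2)$ on average.

For the second term we use
\[
\fs(z')-\fs^{(i)}(z')=-\gamma\eta R_{ii}(z')\big(1+\h^TR^{(i)}(z')^2\h\big).
\]
This is $O(\theta\beta_i)$ when $\chi=1$, so we may expand $\Phi-\Phi^{(i)}$ to first order. Let $F'$ be one of the admissible coefficients $G'\partial_j\Phi$, $G'\bar\partial_j\Phi$, and let $w'$ be $w_j$ or $\bar w_j$ accordingly. By Lemma \ref{lem:apriori} and the replacement rule, we may replace $R_{ii}(z')$ by $\fm_i$ and $F'$ by $\E_iF'$. For $i\in V_a$ and $\chi=1$,
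\[
-\gamma\eta\,\E_i\big[Z_i\big(1+\h^TR^{(i)}(z')^2\h\big)\big]=\partial_{w'}\frac2{N^2}\sum_{j\ne l}S_{ij}S_{il}R^{(i)}_{jl}(z)R_{jl}^{(i)}(z')=2\partial_{w'}(ST(z,z')S)_{aa}+o(\theta^2),
\]
by \eqref{eq:minor} and Cauchy's estimate. Cauchy's estimate also lets us differentiate \eqref{eq:T} in $w'$. Hence
\[
\big\langle r_i\fm_i^2\,\tE\big[F'(\fs(z')-\fs^{(i)}(z'))Z_i\big]\big\rangle=2\gamma\theta^2\,\tE[F'\,\mathcal K(w,w')]+o(\theta^2),
\]
where $\mathcal K$ is computed from $s^E$. Inserting this into \eqref{eq:loop1}, we obtain
\[
\big|\tE\big[G'\big(\mathcal L\Phi(s^E)-u\Phi(s^E)\big)\big]\big|\le CM^{-1/2}+o(1).
\]
We let $N\to\infty$ and then $M\to\infty$, which removes $G_M$ by Lemma \ref{lem:tight}. This gives
\[
\int\zeta_1(u)\,\E\big[\vartheta(\mathcal Z)\big(\mathcal L\Phi-u\Phi\big)(s(u+\cdot))\big]\,\mathrm du=0 .
\]
Finally, we let $\zeta_1$ concentrate at $0$.
\end{proof}

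\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $(s,\mathcal Z)$ be as in Proposition \ref{prop:loop}. We first deduce moment bounds from the loop equation, an idea that goes back to \cite{BMP}. Take $\vartheta=1$, $w=w_1=\ii$, $\xi:=s(\ii)$ and
\[
\Phi=\bar\xi^2f(|\xi|^2),\qquad f(x):=(1+x)^n(1+\epsilon x)^{-n-3}.
\]
Since $|s'(\ii)|+|\mathcal K(\ii,\pm\ii)|\le C|\xi|$, this $\Phi$ is allowed by dominated convergence. As $|f'(x)|\le C_nf(x)/(1+x)$ for $\epsilon\le1$, we get
\[
\E\big[|\xi|^4f(|\xi|^2)\big]\le C_n\E\big[(1+|\xi|)^3f(|\xi|^2)\big].
\]
Hence the left side is bounded uniformly in $\epsilon$. Letting $\epsilon\to0$, we see that $s(\ii)$, and so every $s(w)$, has all moments.

By dominated convergence, Proposition \ref{prop:loop} now extends to $\Phi=\prod_js(w_j)$ and to $\Phi=1$. If $\vartheta$ is positive with $\E\vartheta(\mathcal Z)=1$, Theorem \ref{thm:BH} applies under the measure $\vartheta(\mathcal Z)\,\mathrm d\P$. Thus the poles of $s$ form the Airy$_1$ process and are independent of $\mathcal Z$. Since $\lambda_1\le\tau\le\hL+O_\P(\eta)$, no point escapes to $+\infty$. So vague convergence of the point processes implies convergence of their $k$ largest points.
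\end{proof}

\subsection{Proof of Theorem \ref{thm:sbm}}

We need to know that the edge eigenvectors are nearly orthogonal to the indicator vectors of the communities.

\begin{lemma}\label{lem:flat}
For $v=|V_a|^{-1/2}\sum_{i\in V_a}e_i$ we have $\alpha:=\eta\,\E[1_\Xi\|R(\tau)v\|^2]\to0$.
\end{lemma}

\begin{proof}
In this proof $c$ and $C$ do not depend on $M$. Apply \eqref{eq:iso} with $\nu=\nu_1$, $w=\ii$, $\psi=\one^a$ and $F=G^2$. Multiply by $\sqrt N$ and take imaginary parts. We have $\im v^TRv=-\gamma\eta\|x\|^2$, $\im R_{ii}=O(\theta\beta_i)$ and $\sqrt N\theta\cN\le\sqrt\alpha+N^{-1/6}$. Thus
\[
\mathcal I:=\eta\,\tE[G^2\|x\|^2]\le C\sqrt N\av{\tE|X_iQ_i(G^2)|}+o(1+\sqrt\alpha).
\]
Write $Q_i(G^2)=2G^{(i)}Q_i(G-G^{(i)})+Q_i\big((G-G^{(i)})^2\big)$. By \eqref{eq:G},
\[
\|G-G^{(i)}\|_2\le C\theta M^{(K-1)/2},\qquad\|(G-G^{(i)})^2\|_2=o(\theta).
\]
By \eqref{eq:G} and \eqref{eq:xminor},
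\[
N\theta^2\av{\|G^{(i)}X_i\|_2^2}\le C\eta\av{\tE[(G^{(i)})^2\|x^{(i)}\|^2]}\le C\mathcal I+o(1+\alpha).
\]
Here the constant in the second bound of \eqref{eq:xminor} is $2+o(1)$, whatever $M$ is. Therefore $\mathcal I\le CM^{(K-1)/2}\sqrt{\mathcal I}+o(1+\sqrt\alpha)$, and so $\mathcal I\le CM^{K-1}+o(1+\sqrt\alpha)$.

On the other hand, the parameters with $|E-\tau|\le\eta$ and $|y-Y(\tau)|\le M\theta/2$ give $\mathcal I\ge cM^K\alpha$. Hence $\limsup\alpha\le C/M$ for every $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sbm}]
For $i\in V_a$ and fixed $t$, independence gives
\[
\frac1d\log\E e^{tdD_i}\to\sum_b\pi_bc_{ab}(e^{t\fm_b}-1).
\]
The function $I_a$ is continuous and increasing near $L_0$, because $L_0>\lim\E D_i>0$. In case (1), Chernoff's bound thus gives Assumption \ref{ass:D}. The formula for $\sigma^2$ follows from $\E W_{ij}^2=(c_{ij}+o(1))/(Nd)$.

In case (3), choose $a$ and $c>0$ with $I_a(L_0+2c)\lim(d/\log N)<1$. Take a set $V\subset V_a$ of size $\lfloor N/\log N\rfloor$. The sums $\sum_{j\notin V}H_{ij}^2\fm_j$, $i\in V$, are independent and have the same limiting cumulant generating function as $D_i$. By the G\"artner--Ellis lower bound, each of them exceeds $L_0+c$ with probability at least $N^{-1+c'}$, for some $c'>0$. So Theorem \ref{thm:sharp} applies.

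For (2), let $B_{ij}:=c_{ij}\sqrt d/N$ for all $i,j$. Then $A/\sqrt d=H+B+O(\sqrt d/N)$ in norm, and the error is $o(\eta)$. Write $B=U\Sigma U^T$, where $U$ has orthonormal columns that are constant on communities and $\Sigma$ is diagonal and invertible. The matrix $\Sigma$ has $k_+$ positive entries, and $\Sigma^{-1}\to0$. Put
\[
\mathcal R(z):=U^TR(z)U-\Sigma^{-1}.
\]
On $\Xi$ we have $\mathcal R(\tau)\ge c$. Computing the inertia of $\left(\begin{smallmatrix}\tau-H&U\\U^T&\Sigma^{-1}\end{smallmatrix}\right)$ from its two Schur complements, we see that $H+B$ has exactly $k_+$ eigenvalues above $\tau$.

Let $z=\hL+\gamma\eta w$. By Lemmas \ref{lem:tight} and \ref{lem:flat}, $\mathcal R(z)-\mathcal R(\tau)$ and $\eta\mathcal R'(z)$ tend to zero in probability, locally uniformly in $w\in\C_+$. Hence
\[
\eta\tr(z-H-B)^{-1}-\eta\tr R(z)=\eta\,\partial_z\log\det\mathcal R(z)\to0 .
\]
So the rescaled spectra of $H+B$ and $H$ converge jointly to the same point process. Along subsequences the rescaled $\tau$ converges as well. Its limit lies strictly above all the limit points, since $\tau-\lambda_1\ge\eta$. Thus the $j$-th eigenvalue of $H+B$ below $\tau$ equals $\lambda_j+o_\P(\eta)$.
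\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:BP}}\label{app}

We work on $\cG$, which is preserved when a row and column of $W$ are set to zero. We write $\varepsilon$ for any quantity of the form $\omega^C/q$. The matrix $\overline W:=(|W_{ij}|)+\omega I$ has row sums at most $2\omega$. Let $\ell:=\lceil9\log N/\log q\rceil$, so that
\[
(C\omega)^{\ell+1}=N^{o(1)},\qquad q^{-\ell/3}\le N^{-3}.
\]

\subsection{Existence and proof of (1)}

Given $\mathsf b\in\R^N$, the pair of equations
\[
g_{ij}=\varphi_i(\mathsf b_i-W_{ij}g_{ji}),\qquad g_{ji}=\varphi_j(\mathsf b_j-W_{ij}g_{ij})
\]
is a contraction. Its solution $g_{ji}=\Psi_{ji}(\mathsf b_j,\mathsf b_i)$ equals $\varphi_j(\mathsf b_j)+O(|W_{ij}|)$ in $C^2$, by the implicit function theorem. So \eqref{eq:BP} is equivalent to
\[
\mathsf b=\Psi(\mathsf b),\qquad\Psi_i(\mathsf b):=\sum_jW_{ij}\Psi_{ji}(\mathsf b_j,\mathsf b_i),
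\]
and then $g_i=\varphi_i(\mathsf b_i)$. The Jacobian $\nabla\Psi$ equals $W\diag(\varphi_j'(\mathsf b_j))$ plus a matrix with absolute row and column sums $O(\omega/q^2)$. Hence $\|\nabla\Psi\|\le\varepsilon$, and $|\nabla\Psi|\le C\overline W$ entrywise. In particular, there is a unique fixed point. The map $\Psi$ depends on $(\mathsf b,y)$ only through $\mathsf b-y$. We conclude that
\begin{equation}\label{eq:b}
\|\mathsf b\|\le\varepsilon\sqrt N,\qquad\|\mathsf b-W(1/y)\|\le\varepsilon^2\sqrt N,\qquad\|\mathsf b(y)-\mathsf b(y')\|\le\varepsilon\sqrt N|y-y'| .
\end{equation}
This implies (1). Off $\cG$ that statement is trivial.

\subsection{Proof of (2) and (4)}

Fix $i$. Put $\mathsf d_k:=\mathsf b_k-\mathsf b_k^{(i)}$ for $k\ne i$, and $\mathsf d_i:=0$. For $k\ne i$,
\begin{equation}\label{eq:d}
\mathsf d_k=\Psi_k(\mathsf b)-\Psi_k(\mathsf b-\mathsf d)+\mathsf e_k,\qquad\mathsf e_k:=W_{ki}\Psi_{ik}(\mathsf b_i,\mathsf b_k^{(i)})=W_{ki}g_i+O(W_{ki}^2).
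\end{equation}
Thus $\mathsf d=\sum_{n\ge0}\mathsf J^n\mathsf e$, where $\mathsf e_i=0$ and $\mathsf J$ is an average of $\nabla\Psi$ with row $i$ set to zero. We have
\begin{equation}\label{eq:terms}
\|\mathsf J^n\mathsf e\|\le\varepsilon^{n+1},\qquad|(\mathsf J^n\mathsf e)_k|\le\big((C\overline W)^{n+1}\big)_{ki}.
\end{equation}
Using the second bound for $n\le\ell$ and the first for $n>\ell$, we get $\sum_k|\mathsf d_k|\le N^{o(1)}$.

Let $\mathsf D$ be the matrix whose $i$-th column is $\mathsf d$. Its columns have norm at most $\varepsilon$, and we claim that its rows do too. The term $n=0$ contributes at most $\varepsilon$ to the norm of a row. For $n\ge1$, multiply the two bounds in \eqref{eq:terms} and sum over $i$. This shows that the $n$-th term contributes at most $(C\omega\varepsilon)^{(n+1)/2}$, which proves the claim and (2).

By (2), $\|Q_j\Gamma\|_{L^n}\le N^{-1+o(1)}$ for each fixed $n$. The variable $\E_if(t_i)$ is a function of $(g_k^{(i)})_k$ with Lipschitz constant $C/N$ in the $\ell^1$ norm. By (2) for the minor, it obeys the same bound. Now \eqref{eq:ES} and Markov's inequality give (4) for each $y$. The supremum over $y$ is handled by a grid and (1).

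\subsection{Proof of (3)}

Fix $i$, and put $x_{kl}:=g_{kl}-g^{(i)}_{kl}$ for $k\ne i$ and all $l$. Here $g^{(i)}_{ki}=g^{(i)}_k$, so that $\mathsf b_i-t_i=\sum_jW_{ij}x_{ji}$. By the mean value theorem, $x=\mathcal Bx+x^0$ with
\[
(\mathcal Bx)_{kl}:=a_{kl}\sum_{n\ne l,i}W_{kn}x_{nk},\qquad x^0_{kl}:=a_{kl}W_{ki}g_{ik}1(l\ne i),
\]
where $|a_{kl}|\le C$ and $a_{kl}=a_{kk}+O(q^{-2})$. Consider the norm
\[
\|x\|_*:=\|(x_{kk})_k\|+q^{1/2}\big\|\big(\max_l|x_{kl}-x_{kk}|\big)_k\big\| .
\]
Splitting $x_{nk}=x_{nn}+(x_{nk}-x_{nn})$, we see that the vector $(\sum_{n\ne i}W_{kn}x_{nk})_k$ has norm at most $2\omega q^{-1/2}\|x\|_*$. Moreover,
\[
\sum_k\max_{l\ne i}|W_{kl}x_{lk}|^2\le\sum_{l\ne i}\max_k|x_{lk}|^2\sum_kW_{kl}^2\le\omega q^{-2}\|x\|_*^2 .
\]
Hence $\mathcal B$ has norm at most $C\omega q^{-1/2}\le q^{-1/3}$, and $x=\sum_{n<\ell}\mathcal B^nx^0+O(N^{-2})$ entrywise.

It follows that, uniformly in $y$, $|\mathsf b_i-t_i|$ is at most $1/N$ plus the sum of $\prod C|W_{k_{n-1}k_n}|$ over all non-backtracking walks from $i$ to $i$ of length at most $\ell+1$. Cut each walk when it first revisits a vertex. Summing over the remaining steps costs a factor $N^{o(1)}$. An initial segment of length $n$ has $n$ distinct edges and $n-1$ vertices other than $i$, and there are at most $n$ choices for the revisited vertex. Since $\E|W_{kl}|\le C/N$, these segments have total expected weight at most $\sum_{n\le\ell+1}nC^n/N=N^{-1+o(1)}$. This proves (3).

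\subsection{Proof of (5)}

We expand \eqref{eq:d} to second order at $\mathsf b$. With $\mathsf J_0:=\nabla\Psi(\mathsf b)$, which is the same matrix for all $i$, we get
\[
(1-\mathsf J_0)\mathsf D=W\diag(g)+\mathsf E,\qquad|\mathsf E_{ki}|\le C\sum_l\overline W_{kl}\mathsf D_{li}^2+CW_{ki}^2+\varepsilon^21(k=i).
\]
The absolute row and column sums of $\mathsf E$ are at most $\varepsilon^2$. Hence $\|\mathsf D-W\diag(g)\|\le\varepsilon^2$.

For $k\ne i$ we have $g_k-g_k^{(i)}=\varphi_k'(\mathsf b_k)\mathsf D_{ki}+O(\mathsf D_{ki}^2)$, and $\varphi_k'(\mathsf b_k)=y_k^{-2}+O(|\mathsf b_k|)$. Put $\xi:=W(1/y)$ and $\xi':=W(v/y^2)$. Using \eqref{eq:b}, we obtain
\[
\sum_kv_kg_k-\sum_{k\ne i}v_kg_k^{(i)}=\varphi_i(\xi_i)\,(v_i+\xi_i')+\mathrm{err}_i,\qquad\av{\mathrm{err}_i^2}\le\varepsilon^4 .
\]
By symmetry within communities, $\|\mathrm{err}_i\|_{L^2}\le\varepsilon^2$ for each $i$. By \eqref{eq:ros}, $\xi_i$ and $\xi_i'$ are $O(1/q)$ in $L^4$. So the right side equals
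\[
v_i/y_i+v_iy_i^{-2}\xi_i+y_i^{-1}\xi_i'
\]
up to an error $\varepsilon^2$ in $L^2$. The last two terms add up to $Q_i\sum_{j,k}v_jy_j^{-2}y_k^{-1}W_{jk}$. Applying $Q_i$ to both sides proves (5). \qed

\end{document}
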